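\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\x{\mathbf x}
\def\y{\mathbf y}
\def\z{\mathbf z}
\def\hh{\hat h_\phi}
\def\Nv{\mathrm N v}

\theoremstyle{plain}
  \newtheorem{thm}{Theorem}[section]
  \newtheorem{prop}[thm]{Proposition}
  \newtheorem{lem}[thm]{Lemma}
  \newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
  \newtheorem{rem}{Remark}

\begin{document}
\title[A polynomial bound for rational preperiodic points]{A polynomial bound for the number of rational preperiodic points of an endomorphism of $\P^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field of degree $D$ and $\phi$ be an endomorphism of $\P^N$ of degree $d\geq 2$ defined over $K$. It is proved that $\phi$ has at most $C(N,d)\,(Dh)^N\log^{3N}(3Dh)$ preperiodic points in $\P^N(K)$, where $h\geq 1$ is the logarithmic height of the conjugacy class of $\phi$. The exponent of $D$ is optimal. The bound also holds for points of small canonical height, and it has a version on every subvariety. For a fixed map it is sharpened to $O((D\log D)^N)$, which extends theorems of Baker on $\P^1$ and of Masser on abelian varieties to all polarized dynamical systems. In particular, the points of period $n$ generate a field of degree at least $c\,d^n/n$.
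\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the number of points with finite orbit of an algebraic dynamical system over a number field. Background can be found in Silverman's book \cite{Sil}.

Let $K$ be a number field and $D=[K:\Q]$. Let $\phi:\P^N\to\P^N$ be an \emph{endomorphism of degree} $d\geq 2$ over $K$, that is, a map given by $N+1$ forms of degree $d$ with no common zero in $\P^N(\overline K)$. Write $\phi^{\circ n}$ for its $n$th iterate. A point is \emph{preperiodic} if its forward orbit is finite. This happens exactly when its canonical height $\hh$ vanishes. Denote by $h(\phi)$ the absolute logarithmic height of the vector of coefficients of $\phi$, and put
$$h_*(\phi):=\max\Big\{1,\ \inf_{g\in \mathrm{PGL}_{N+1}(\overline K)}h(g\circ\phi\circ g^{-1})\Big\}.$$
Northcott \cite{Nor} proved that $\P^N(K)$ contains finitely many preperiodic points. His argument gives a bound which is exponential in both $D$ and $h(\phi)$. Morton and Silverman \cite{MS} conjectured that there is a bound depending only on $N$, $d$ and $D$.

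The classical approach to this conjecture is local. Reduction at a good prime bounds the periods of the rational cycles (\cite{MS,Fak01,Hutz}). Fan and Liao \cite{FL} described the whole local picture for a convergent power series on the integers of a finite extension of $\Q_p$. Unless an iterate is the identity, the space splits into a finite set of periodic points, a union of minimal components, and the basins of these. For global counting the local approach has two defects. It depends on the size of a residue field, which can be exponential in $D$. Moreover, it gives no uniform control of the preperiodic points in the basins. For instance, for odd $p$ the polynomial $x^2-p^{2^k}x$ has a point of $\Z_p$ which first reaches the fixed point $0$ after $k+1$ steps.

In dimension one, global methods do better. There are bounds in terms of the number of bad places (\cite{Ben,CP}), and a proof of the conjecture for $z^d+c$ with $d\geq4$ has recently been announced in \cite{Zha}. As for the dependence on the field, Baker \cite{Bak} proved the following result.
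\smallskip

\noindent{\bf Theorem A.} {\em Let $\phi$ be an endomorphism of $\P^1$ of degree at least $2$ over a number field $K_0$. There are $c,C>0$ such that for every number field $K\supset K_0$ of degree $D$,
$$\#\{x\in\P^1(K):\hh(x)\leq c/D\}\leq C\,D\log (2D).$$}

For an abelian variety of dimension $g$, the corresponding bound $C(D\log 2D)^g$ is due to Masser \cite{Mas}. Explicit bounds in terms of the Faltings height are given by Gaudron and R\'emond \cite{GR}. These results use the group law.

Much less is known for $N\geq 2$, where the points to be counted may lie on subvarieties about which one has no information. Looper \cite{Loo} extended Baker's estimate for Green functions to all dimensions. Yap \cite{Yap} showed that the preperiodic points of degree at most $D$ lie on a hypersurface of degree $O(D^{\kappa})$, with $\kappa$ depending on $\phi$. He deduced a polynomial bound for the number of periodic points on $\P^2$, provided that there are only finitely many periodic curves. (These statements concern all fields of degree at most $D$ together, whereas we count in one field, as in the conjecture.) To our knowledge, no bound polynomial in $D$, and none polynomial in $h(\phi)$, was available for the preperiodic points of an arbitrary endomorphism of $\P^N$.

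We will obtain a bound which is polynomial in both at once. Throughout, a \emph{subvariety} is closed, reduced and irreducible over $\overline K$. It need not be invariant.

\begin{thm}\label{main}
There are constants $c,C>0$, depending only on $N$ and $d$, with the following property. Let $K$ be a number field of degree $D$ and $\phi$ be an endomorphism of $\P^N$ of degree $d$ over $K$. Put $h=h_*(\phi)$ and $\lambda=\log(3Dh)$. Then for every subvariety $X\subset\P^N$,
$$\#\Big\{x\in X\cap\P^N(K):\ \hh(x)\leq \frac{c}{D\lambda^2}\Big\}\leq C\deg(X)\,\big(Dh\lambda^3\big)^{\dim X}.$$
In particular, $\phi$ has at most $C(Dh)^N\lambda^{3N}$ preperiodic points in $\P^N(K)$.
\end{thm}

The exponent of $D$ cannot be lowered: the map $[x_0^d:\cdots:x_N^d]$ has at least $l^N$ preperiodic points over the $l$th cyclotomic field. The theorem does not settle the Morton--Silverman conjecture, which asks for no dependence on $h$ at all.

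If either the map or the field is fixed, one logarithm is enough.

\begin{thm}\label{fixed}
{\rm (i)} Let $\phi$ be an endomorphism of $\P^N$ of degree $d$ over a number field $K_0$. There is $C=C(\phi)$ such that for every number field $K\supset K_0$ of degree $D$ and every subvariety $X$,
$$\#\{x\in X\cap\P^N(K):\hh(x)\leq 1/D\}\leq C\deg(X)\,(D\log 2D)^{\dim X}.$$
{\rm (ii)} Let $K$ be a number field. There is $C=C(K,N,d)$ such that every endomorphism $\phi$ of degree $d$ over $K$ has at most $C\deg(X)(H\log 3H)^{\dim X}$ preperiodic points in $X\cap\P^N(K)$, for every subvariety $X$. Here $H=\max\{1,h(\phi)\}$.
\end{thm}

An endomorphism $\phi$ of a projective variety is \emph{polarized} if $\phi^*L\simeq L^{\otimes d}$ for an ample line bundle $L$ and some $d\geq2$. Such a system extends to a projective space. So Theorem \ref{fixed} (i) contains both Theorem A and Masser's theorem, and Theorem \ref{main} gives the following.

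\begin{cor}\label{family}
{\rm (i)} Let $B$ be a quasi-projective variety over a number field $K_0$, with the Weil height $h_B$ of a projective embedding. Let $\mathcal X\to B$ be a projective morphism with geometrically integral fibres of dimension $n$. Let $\phi$ be an endomorphism of $\mathcal X$ over $B$, polarized by a relatively ample line bundle. There is $C>0$ such that for every $K\supset K_0$ of degree $D$ and every $b\in B(K)$, the fibre $\mathcal X_b(K)$ contains at most $C(Dh)^n\log^{3n}(3Dh)$ preperiodic points, where $h=\max\{1,h_B(b)\}$.

{\rm (ii)} Let $A$ be a principally polarized abelian variety of dimension $g$ over a number field $K$ of degree $D$. Let $h$ be the maximum of $1$ and its stable Faltings height. Then
$$\#A(K)_{\rm tors}\leq C(g)\,(Dh)^g\log^{3g}(3Dh).$$
\end{cor}

Exponential lower bounds for the degree of the field generated by the points of period $n$ were obtained by Yap \cite{Yap} on surfaces and by Dinh and Yap \cite{DY} in higher dimension. We get the best possible base of the exponential.

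\begin{cor}\label{fields}
Let $\phi$ be an endomorphism of $\P^N$ of degree $d$ over a number field $K_0$. Let $S_n$ be either the set of fixed points of $\phi^{\circ n}$, or the set $(\phi^{\circ n})^{-1}(a)$, where $a\in\P^N(K_0)$ is not a critical value of any iterate. There is $c>0$ such that $[K_0(S_n):\Q]\geq c\,d^n/n$ for all $n\geq1$.
\end{cor}

Let us indicate what is borrowed and what is new. Our arithmetic input is a determinant estimate of Baker \cite{Bak} and Looper \cite{Loo}. We apply it to the forms restricted to an arbitrary finite set, so that no genericity is required. It shows that the nonzero maximal minors of an evaluation matrix at small points all have about the same size. The main new step (Proposition \ref{key}) is a statement of complex linear algebra: points with this property impose almost independent conditions on forms of low degree. It replaces zero estimates and any induction on subvarieties. It also uses no regularity of the Green function, and this is why Theorem \ref{main} is uniform in $\phi$.

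The sections are arranged as follows. Section \ref{S-heights} recalls canonical heights. Section \ref{S-forms} contains the determinant estimate. The linear algebra is developed in Section \ref{S-balanced}. Theorems \ref{main} and \ref{fixed} are proved in Section \ref{S-proof}, and the corollaries in Section \ref{S-appl}.

\bigskip
\section{Number fields and canonical heights}\label{S-heights}
The facts of this section are standard (see \cite{CS,Sil}), but we need to know how the constants depend on $\phi$. From now on, $C_1,C_2,\dots$ denote positive constants depending only on $N$ and $d$.

For a place $v$ of $K$, let $|\cdot|_v$ be the absolute value extending the usual or the $p$-adic absolute value of $\Q$. Put $n_v=[K_v:\Q_v]/D$. Then $n_v\geq 1/D$, $\sum_{v\mid\infty}n_v=1$, and $\sum_v n_v\log|a|_v=0$ for $a\in K^*$. Denote by $\|\cdot\|_v$ the maximum norm of a vector. A \emph{lift} of $x\in\P^N$ is a vector $\x$ of homogeneous coordinates of $x$.

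Let $\Phi=(\Phi_0,\dots,\Phi_N)$ be forms defining $\phi$, normalized so that one coefficient equals $1$. The largest absolute value $\|\Phi\|_v$ of a coefficient is then at least $1$, and $h(\phi)=\sum_vn_v\log\|\Phi\|_v$. Put $H=\max\{1,h(\phi)\}$. The \emph{Green function} at $v$ is
$$G_v(\x)=\lim_{k\to\infty}d^{-k}\log\|\Phi^{\circ k}(\x)\|_v\qquad(\x\neq0).$$
It is continuous, and it satisfies $G_v(a\x)=G_v(\x)+\log|a|_v$ and $G_v(\Phi(\x))=dG_v(\x)$. For $x\in\P^N(K)$ we have $\hh(x)=\sum_vn_vG_v(\x)$.

\begin{lem}\label{green}
There are numbers $c_v\geq0$, almost all zero, such that
$$\big|G_v(\x)-\log\|\x\|_v\big|\leq c_v\qquad\text{and}\qquad\sum_vn_vc_v\leq C_1H.$$
If $v$ is finite and $c_v=0$, then $\|\Phi\|_v=1$. The norms $\Nv$ of the finite places with $c_v\neq0$ satisfy $\sum\log\Nv\leq C_1DH$.
\end{lem}
\begin{proof}
Let $R\neq0$ be the resultant of $\Phi_0,\dots,\Phi_N$ (see \cite{Jou}). There is an integer $e=e(N,d)\geq d$ such that for each monomial $\mu$ of degree $e$,
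\begin{equation}\label{res}
R\,\mu=A_{\mu,0}\Phi_0+\cdots+A_{\mu,N}\Phi_N .
\end{equation}
Here the $A_{\mu,i}$ are forms of degree $e-d$. Their coefficients and $R$ are universal polynomials over $\Z$ in the coefficients of $\Phi$, say of degree at most $a\geq 1$. Put
$$c_v=\gamma_v+a\log\|\Phi\|_v+\log^+|1/R|_v,$$
where $\gamma_v=0$ for finite $v$, and $\gamma_v$ is a large constant depending on $N,d$ for infinite $v$. The triangle inequality and \eqref{res} give $\big|\log\|\Phi(\x)\|_v-d\log\|\x\|_v\big|\leq c_v$. The first assertion follows by telescoping. The second holds because the height of $R$ is $O(H)$. Finally, if $v$ is finite and $c_v\neq0$, then $n_vc_v\geq(\log\Nv)/D$.
\end{proof}

\bigskip
\section{Forms which are small at every place}\label{S-forms}
The construction in the next lemma is due to Baker \cite{Bak} for $N=1$ and to Looper \cite{Loo} in general. Put $\ell_m=e(1+\log_2m)$.

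\begin{lem}\label{span}
For each $m\geq1$, the space of forms of degree $m$ over $K$ is spanned by a set $\mathcal B_m$ of products of coordinates of the maps $\Phi^{\circ k}$, $k\geq0$, such that
$$\log|s(\x)|_v\leq mG_v(\x)+\ell_mc_v$$
for all $s\in\mathcal B_m$, all places $v$ and all nonzero $\x\in\overline{K_v}^{\,N+1}$.
\end{lem}
\begin{proof}
By \eqref{res}, the monomials of degree less than $e$ generate the polynomial ring as a module over $K[\Phi_0,\dots,\Phi_N]$. So a form of degree $m$ is a sum of terms $\mu\cdot(P\circ\Phi)$, where $\mu$ is such a monomial and $P$ is a form of degree at most $m/d$. Repeat this with $P$. We find that the forms of degree $m$ are spanned by the products
$$s=\prod_{0\leq k\leq\log_dm}\mu_k\circ\Phi^{\circ k},$$
where $\mu_k$ is a monomial of degree $a_k<e$ and $\sum a_kd^k=m$. By Lemma \ref{green}, we have $\log\|\Phi^{\circ k}(\x)\|_v\leq d^kG_v(\x)+c_v$. Since $\sum a_k\leq\ell_m$, the estimate follows.
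\end{proof}

Let $S\subset\P^N(K)$ be a nonempty finite set, and choose a lift of each of its points. Define
$$V_m(S):=\{(s(\x))_{x\in S}:\ s\text{ a form of degree }m\}\subset K^S,\qquad r_m(S):=\dim V_m(S).$$
The number $r_m(S)$ is the Hilbert function of $S$. It does not depend on the lifts or on the ground field. It is non-decreasing in $m$, as one sees by multiplying by a linear form with no zero on $S$. We set $r_m(\emptyset)=0$. If $S$ lies on a subvariety $X$ of dimension $n$, then Chardin's bound \cite{Cha} for the Hilbert function of $X$ gives
\begin{equation}\label{chardin}
r_m(S)\leq\deg(X)\binom{m+n}{n}\leq\deg(X)(m+1)^n .
\end{equation}

Let $m\geq 1$ and $r=r_m(S)$. Choose $s_1,\dots,s_r\in\mathcal B_m$ whose values form a basis of $V_m(S)$. For $I\subset S$ with $|I|=r$, put $p_I=\det(s_i(\x))_{1\leq i\leq r,\,x\in I}$. These are the Pl\"ucker coordinates of $V_m(S)$. If $p_I\neq0$, define the \emph{defect} of $I$ at $v$ by
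$$\delta_v(I):=rb_v-\log|p_I|_v+m\sum_{x\in I}G_v(\x),$$
where $b_v=\ell_mc_v$ for finite $v$ and $b_v=\ell_mc_v+\frac12\log r$ for infinite $v$. The defect does not depend on the lifts.

\begin{prop}\label{defect}
Suppose that $\hh\leq\varepsilon$ on $S$ and that $p_I\neq0$. Then $\delta_v(I)\geq0$ for all $v$, and
$$\sum_vn_v\delta_v(I)\leq r\,(C_2H\log 2m+m\varepsilon).$$
\end{prop}
\begin{proof}
The first assertion follows from Lemma \ref{span}, by the ultrametric inequality at finite places and by Hadamard's inequality at infinite places. By the product formula, the sum equals $r\sum_vn_vb_v+m\sum_{x\in I}\hh(x)$. It remains to use Lemma \ref{green} and $r\leq(2m)^N$.
\end{proof}

\bigskip
\section{Balanced configurations in $\C^{N+1}$}\label{S-balanced}
No dynamics and no arithmetic appear in this section.

A \emph{configuration} is a finite set $\Sigma\subset\C^{N+1}$ of nonzero vectors, no two of which are proportional. For $S\subset\Sigma$, define $V_m(S)\subset\C^S$ and $r_m(S)$ as above, with the given vectors as lifts. Let $\Delta\geq1$. We say that $\Sigma$ is \emph{$\Delta$-balanced up to degree $M$} if, for every nonempty $S\subset\Sigma$ and every $0\leq m\leq M$, any two nonzero Pl\"ucker coordinates of $V_m(S)$ satisfy
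$$|p_{I'}|\leq e^{\Delta|S|}\,|p_I|.$$
For $m=0$ this always holds, since $V_0(S)$ consists of the constants.

Give $\C^S$ and its subspaces the standard hermitian norm. If $p_I\neq0$, then the restriction map $R_I:V_m(S)\to\C^I$ is bijective and has norm at most $1$. By the Cauchy--Binet formula, its determinant in orthonormal bases has absolute value $|p_I|/(\sum_{I'}|p_{I'}|^2)^{1/2}$. So in a balanced configuration
\begin{equation}\label{detR}
|\det R_I|\geq 2^{-|S|/2}e^{-\Delta|S|}\geq e^{-3\Delta|S|/2}.
\end{equation}

We will use two elementary facts on linear maps between hermitian spaces. Singular values are listed in decreasing order.

\indent{\rm (a)} Composing on either side with a map of norm at most $1$ does not increase the $i$th singular value, for any $i$.

\indent{\rm (b)} A bijective map $R$ of norm at most $1$ multiplies the volume on any subspace by a factor at least $|\det R|$.

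The first follows from the min-max principle. For the second, the factor on a subspace of dimension $\rho$ is at least the product of the $\rho$ smallest singular values, and the remaining ones are at most $1$.

The Hilbert function is always subadditive in the set. Our first lemma shows that it is almost additive when a balanced configuration is cut along a level of a linear form, at the price of raising the degree.

\begin{lem}\label{cut}
Let $S$ be $\Delta$-balanced up to degree $k+j$, where $k\geq0$ and $j\geq1$. Let $t$ be a linear form with no zero on $S$. For $\tau\in\R$, put
$$A_\tau=\{\x\in S:\log|t(\x)|\leq\tau\},\qquad B_\tau=S\setminus A_\tau .$$
Then
$$\int_\R\big(r_{k+j}(A_\tau)+r_k(B_\tau)-r_{k+j}(S)\big)^+\,d\tau\leq\frac{3\Delta|S|}{j}.$$
\end{lem}
\begin{proof}
Write $w=\log|t|$ and $\rho=r_k(S)$. Go through the points of $S$ in order of decreasing $w$, and keep each point which increases $r_k$. This gives a set $J$ such that $R_J:V_k(S)\to\C^J$ is bijective and $|J\cap B_\tau|=r_k(B_\tau)$ for all $\tau$. In the same way, going in order of increasing $w$, we get a set $I$ such that $R_I:V_{k+j}(S)\to\C^I$ is bijective and $|I\cap A_\tau|=r_{k+j}(A_\tau)$ for all $\tau$. Note that $|I|\geq|J|=\rho$.

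Let $\alpha_1\geq\alpha_2\geq\cdots$ be the values of $w$ on $I$, and $\beta_1\geq\cdots\geq\beta_\rho$ its values on $J$. Then
$$\#\{i:\beta_i>\tau\}=r_k(B_\tau),\qquad\#\{i:\alpha_i>\tau\}=r_{k+j}(S)-r_{k+j}(A_\tau).$$
So the integrand is the number of $i\leq\rho$ with $\alpha_i\leq\tau<\beta_i$, and the integral equals $\sum_{i\leq\rho}(\beta_i-\alpha_i)^+$.

Multiplication by $t^j$ is an injective map $T:V_k(S)\to V_{k+j}(S)$. Let $\sigma_1,\dots,\sigma_\rho$ be its singular values. We estimate them through $J$ and through $I$.

Let $y_i$ be the singular values of $u\mapsto(Tu)|_J$. This map is $R_J$ followed by a diagonal matrix whose entries have absolute values $e^{j\beta_i}$. By (a),
$$y_i\leq\sigma_i,\qquad y_i\leq e^{j\beta_i},\qquad\text{and}\qquad\prod_{i\leq\rho}\frac{e^{j\beta_i}}{y_i}=|\det R_J|^{-1}.$$

Let $z_i$ be the singular values of $R_IT:u\mapsto(Tu)|_I$. This map is also the restriction $V_k(S)\to\C^I$ followed by a diagonal matrix whose entries have absolute values $e^{j\alpha_i}$. By (a) and (b),
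$$z_i\leq\sigma_i,\qquad z_i\leq e^{j\alpha_i},\qquad\text{and}\qquad\prod_{i\leq\rho}\frac{\sigma_i}{z_i}\leq|\det R_I|^{-1}.$$

It follows that
$$e^{j(\beta_i-\alpha_i)}\leq\frac{e^{j\beta_i}}{z_i}\leq\frac{e^{j\beta_i}}{y_i}\cdot\frac{\sigma_i}{z_i},$$
and both factors on the right are at least $1$. Hence, by \eqref{detR},
$$j\sum_{i\leq\rho}(\beta_i-\alpha_i)^+\leq-\log|\det R_J|-\log|\det R_I|\leq3\Delta|S|.\qedhere$$
\end{proof}

Next we show that a useful cut always exists, however the points are clustered and whatever the lengths of the vectors are.

\begin{lem}\label{spread}
Let $S$ be a configuration with $|S|\geq2$. There are a linear form $t$ with no zero on $S$ and an interval of length greater than $1/3$ such that, for all $\tau$ in this interval, both $A_\tau$ and $B_\tau$ have at least $|S|/400$ elements.
\end{lem}
\begin{proof}
Let $n=|S|$. Choose linear forms $s_0,s_1$ such that $s_0$ has no zero on $S$ and $u=s_1/s_0$ is injective on $S$. We first find $c\in\C\setminus u(S)$ and $P,Q\subset S$ such that
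\begin{equation}\label{PQ}
|P|,|Q|\geq n/100,\qquad|u(\y)-c|\geq2|u(\x)-c|\quad(\x\in P,\ \y\in Q).
\end{equation}
If $n\leq100$, take two distinct singletons, and take $c$ close to $u(P)$.

If $n>100$, put $q=\lceil n/100\rceil\geq2$. Among the closed discs containing at least $q$ points of $u(S)$, take one of least radius $\rho>0$. Let $c_0$ be its centre and $P$ be its preimage in $S$. A square of side $8\rho$ is a union of $36$ squares of side $4\rho/3$, each of which lies in a disc of radius less than $\rho$. So the disc $|z-c_0|\leq4\rho$ contains at most $36(q-1)<0.36\,n$ points of $u(S)$. Let $Q$ be the preimage of its complement. Any $c\notin u(S)$ with $|c-c_0|\leq\rho/2$ satisfies \eqref{PQ}.

Now put $t_0=s_0$, $t_1=s_1-cs_0$ and $w_i=\log|t_i|$. Then $w_1-w_0=\log|u-c|$. Let $l=\lceil n/400\rceil$. Let $a_i$ be the $l$th smallest and $a_i'$ the $l$th largest value of $w_i$ on $S$, counted with multiplicity. At most $4(l-1)<n/100$ points fail one of the conditions $a_i\leq w_i\leq a_i'$ $(i=0,1)$. Hence some $\x\in P$ and some $\y\in Q$ satisfy both of them, and
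$$\log2\leq(w_1-w_0)(\y)-(w_1-w_0)(\x)\leq(a_0'-a_0)+(a_1'-a_1).$$
So $a_i'-a_i\geq\frac12\log2>\frac13$ for some $i$. Take $t=t_i$ and the interval $[a_i,a_i')$.
\end{proof}

Repeated cutting gives the main result of this section.

\begin{prop}\label{key}
Let $\Sigma$ be a configuration with $|\Sigma|\geq 2$ which is $\Delta$-balanced up to degree $M$. If $M\geq4\cdot10^6\,\Delta\log^2|\Sigma|$, then $|\Sigma|\leq2\,r_M(\Sigma)$.
\end{prop}
\begin{proof}
Put $\theta=399/400$, $L=\lceil400\log|\Sigma|\rceil$ and $j=\lceil18\Delta L\rceil$. Then $|\Sigma|\leq\theta^{-L}$, and $Lj\leq19\Delta L^2\leq M$ because $L\leq402\log|\Sigma|$. We prove by induction on $0\leq i\leq L$ that
\begin{equation}\label{ind}
r_{ij}(S)\geq\Big(1-\frac{i}{2L}\Big)|S|\qquad\text{for all }S\subset\Sigma\text{ with }|S|\leq\theta^{-i}.
\end{equation}
This is clear when $|S|\leq1$, and in particular when $i=0$.

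Assume \eqref{ind} for some $i<L$, and let $2\leq|S|\leq\theta^{-i-1}$. Take the form $t$ and the interval of Lemma \ref{spread}. By Lemma \ref{cut} with $k=ij$, there is $\tau$ in this interval such that
$$r_{(i+1)j}(S)\geq r_{(i+1)j}(A_\tau)+r_{ij}(B_\tau)-\frac{9\Delta|S|}{j}\geq r_{ij}(A_\tau)+r_{ij}(B_\tau)-\frac{|S|}{2L}.$$
Both $A_\tau$ and $B_\tau$ have at most $\theta|S|\leq\theta^{-i}$ elements. Applying \eqref{ind} to them, we get \eqref{ind} for $i+1$.

For $i=L$ we obtain $r_M(\Sigma)\geq r_{Lj}(\Sigma)\geq|\Sigma|/2$.
\end{proof}

\bigskip
\section{Counting small points}\label{S-proof}
We first check that small points form balanced configurations. Fix an embedding $K\subset\C$ and let $v_0$ be the corresponding place. To a finite set $\Sigma\subset\P^N(K)$ we attach a configuration by choosing for each point a lift $\x\in\C^{N+1}$ with $G_{v_0}(\x)=0$.

\begin{prop}\label{balanced}
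Let $h=h_*(\phi)$ and $M\geq1$. If $\hh\leq\varepsilon$ on $\Sigma$, then the configuration attached to $\Sigma$ is $\Delta$-balanced up to degree $M$, with
$$\Delta=D\,(C_3h\log 2M+M\varepsilon).$$
\end{prop}
\begin{proof}
Let $S\subset\Sigma$ and $1\leq m\leq M$. Let $p_I,p_{I'}$ be nonzero Pl\"ucker coordinates of $V_m(S)$, computed with the chosen complex lifts.

Take a finite extension $K'$ of $K$ and $g\in\mathrm{GL}_{N+1}(K')$ such that $\phi'=g\circ\phi\circ g^{-1}$ has $h(\phi')\leq2h$. We apply Section \ref{S-forms} to $\phi'$ and $g(S)$ over $K'$. The canonical height of $\phi'$ is at most $\varepsilon$ on $g(S)$. The normalized forms defining $\phi'$ are $a\,g\circ\Phi\circ g^{-1}$ for a scalar $a$.

A place $w$ of $K'$ above $v_0$ comes from an embedding $K'\subset\C$ which extends the given one. The Green function of $\phi'$ at $w$ satisfies
$$G'_w(g\x)=G_{v_0}(\x)+\frac{\log|a|_w}{d-1}.$$
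So it takes the same value at all the vectors $g\x$, $x\in S$. With these vectors as lifts, $V_m(g(S))=V_m(S)$. Hence the defects for $\phi'$ satisfy
$$\log\frac{|p_{I'}|}{|p_I|}=\delta_w(gI)-\delta_w(gI')\leq\delta_w(gI)\qquad\text{for every }w\mid v_0 .$$
We have $\sum_{w\mid v_0}n_w=n_{v_0}\geq1/D$. So Proposition \ref{defect} gives
$$\log\frac{|p_{I'}|}{|p_I|}\leq D\,|S|\,(2C_2h\log2m+m\varepsilon).$$
Take $C_3=\max\{2,2C_2\}$, so that $\Delta\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Note that $\lambda\geq1$. Let $A\geq3$ and $c>0$ be constants to be chosen. Put
$$M=\lceil ADh\lambda^3\rceil,\qquad\varepsilon=\frac{c}{D\lambda^2},\qquad E=\{x\in\P^N(K):\hh(x)\leq\varepsilon\}.$$
Let $\Sigma\subset E$ be a set with $2\leq|\Sigma|\leq2(M+1)^N+1$. Both $\log2M$ and $\log|\Sigma|$ are at most $C_4\lambda\log A$. So the number $\Delta$ of Proposition \ref{balanced} satisfies
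$$4\cdot10^6\,\Delta\log^2|\Sigma|\leq C_5(\log A)^3Dh\lambda^3+C_5(\log A)^2cM.$$
Choose $A$ with $C_5(\log A)^3\leq A/2$, and then $c$ with $C_5(\log A)^2c\leq1/2$. These choices depend only on $N$ and $d$, and they make the right side at most $M$. By Proposition \ref{key},
\begin{equation}\label{half}
|\Sigma|\leq2\,r_M(\Sigma).
\end{equation}

Since $r_M(\Sigma)\leq(M+1)^N$, the set $E$ has no subset with exactly $2(M+1)^N+1$ elements. So $|E|\leq2(M+1)^N$, and \eqref{half} holds for every subset of $E$. Apply it to $E\cap X$. By \eqref{chardin}, we get $|E\cap X|\leq2\deg(X)(M+1)^{\dim X}$, which is the required bound.
\end{proof}

\begin{rem}
The constants in Theorem \ref{main} are effective. Applying the theorem to a forward orbit, we see that a point $x\in\P^N(K)$ which is not preperiodic satisfies $\hh(x)\geq\exp(-C_6(Dh\lambda^3)^N)$.
\end{rem}

When $\phi$ is fixed we can use the continuity of its Green function and work in a small ball, as Baker does on $\P^1$. We estimate the determinant by Taylor expansion, in the manner of \cite{BP}. What removes the need for genericity is to do this on a minimal dependent set. Inequality \eqref{CB} below for such sets is the classical Cayley--Bacharach inequality (see \cite{GKR}).

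\begin{proof}[Proof of Theorem \ref{fixed} {\rm (i)}]
Fix an embedding $K_0\subset\C$ and let $G$ be the corresponding Green function. Put $\theta=e^{-40}$. For $a\in\P^N(\C)$, choose a standard affine chart containing $a$. For $z$ in this chart, let $\z$ be the lift whose distinguished coordinate is $1$, and put $g(z)=G(\z)$. Let $U_a'$ be a closed ball with centre $a$ on which $|g-g(a)|\leq1$. Let $U_a$ be the concentric open ball whose radius is $\theta$ times that of $U_a'$. Finitely many of the $U_a$ cover $\P^N(\C)$, and this cover does not depend on $K$.

Extend the embedding to $K$ and let $v_0$ be its place. Let $E_a$ be the set of points of $\P^N(K)\cap U_a$ with $\hh\leq1/D$. Choose an even integer $m=2k\geq 2$ such that
\begin{equation}\label{choice}
m>C_2DH\log2m\qquad\text{and}\qquad m=O_\phi(D\log2D).
\end{equation}
We claim that $r_m(S)=|S|$ for every finite $S\subset E_a$. By \eqref{chardin}, this gives $|E_a\cap X|\leq\deg(X)(m+1)^{\dim X}$, and the theorem follows.

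Suppose that the claim fails, and let $S'$ be a minimal set with $r_m(S')<|S'|$. Write $|S'|=r+1$. Two distinct points impose independent conditions, so $r\geq2$. There is a relation $\sum_{z\in S'}\gamma_zs(\z)=0$ which holds for all forms $s$ of degree $2k$, and by minimality no $\gamma_z$ vanishes. So $V_k(S')$ is totally isotropic for the nondegenerate bilinear form $\sum\gamma_zu_zu_z'$ on $\C^{S'}$. Let $S$ be $S'$ with one point removed. Then $r_m(S)=|S|=r$, and
\begin{equation}\label{CB}
r_k(S)\leq r_k(S')\leq\frac{r+1}2\leq\frac{3r}4 .
\end{equation}

Take $s_1,\dots,s_r\in\mathcal B_m$ for the set $S$, as in Section \ref{S-forms}. By Lemma \ref{span}, on $U_a'$ we have
$$|s_i(\z)|\leq W:=\exp\big(\ell_mc_{v_0}+mg(a)+m\big).$$
By Cauchy's inequality on the lines through $a$, the homogeneous part of degree $l$ of the Taylor expansion of $s_i$ at $a$ is bounded by $W\theta^l$ on $U_a$. So $s_i=P_i+Q_i$, where $P_i$ is a polynomial in $z$ of degree at most $k$, and $|P_i|\leq2W$, $|Q_i|\leq W\theta^k$ on $U_a$.

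Expand $p_S=\det(P_i(z)+Q_i(z))$ by rows into $2^r$ determinants. The rows $(P_i(z))_{z\in S}$ lie in $V_k(S)$. By \eqref{CB}, a nonzero term has at least $r/4$ rows of the form $(Q_i(z))_{z\in S}$. Hadamard's inequality gives
$$|p_S|\leq2^r\,r^{r/2}\,(2W)^r\,\theta^{kr/4}.$$
Since $g\geq g(a)-1$ on $S$, it follows that
$$\delta_{v_0}(S)\geq r\,(5m-2m-\log4)\geq2rm.$$
Proposition \ref{defect} now gives $2m/D\leq C_2H\log2m+m/D$. This contradicts \eqref{choice}.
\end{proof}

When $K$ is fixed we can use the finite places instead, as in the $p$-adic determinant method \cite{HB}.

\begin{proof}[Proof of Theorem \ref{fixed} {\rm (ii)}]
Let $S$ be the set of preperiodic points in $X\cap\P^N(K)$. Put $r=|S|$ and $n=\dim X$. Let $Y=AH\log3H$, where $A$ is large in terms of $K,N,d$. Suppose that $r\geq2(N+1)\deg(X)Y^n$. We apply Proposition \ref{defect} with $m=r$, $\varepsilon=0$ and $I=S$. This is allowed because $r$ distinct points impose independent conditions on forms of degree $r$.

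Let $v$ be a finite place with $c_v=0$ and $\Nv\leq Y$. The reduction of $X$ at a place above $v$ has pure dimension $n$ and degree at most $\deg X$. By B\'ezout's inequality, each of the $N+1$ standard charts contains at most $\deg(X)(\Nv)^n$ of its points over the residue field of $v$. So $S$ meets at most $r/2$ residue classes.

Choose lifts with $\|\x\|_v=1$ which are congruent within each class. Then $G_v(\x)=0$ and $b_v=0$. The forms in $\mathcal B_m$ have $v$-integral coefficients, so the columns of $(s_i(\x))$ are congruent within each class. Hence $p_S$ has valuation at least $r/2$ at $v$, and $n_v\delta_v(S)\geq r(\log\Nv)/(2D)$.

Sum over these places. By the prime ideal theorem and Lemma \ref{green}, the sum of their $\log\Nv$ is at least $Y/2-C_1DH$. Proposition \ref{defect} gives
$$Y/2-C_1DH\leq2C_2DH\log2r.$$
By Theorem \ref{main} for $\P^N$, we have $\log2r=O_{K,N,d}(\log3H)$. This is a contradiction when $A$ is large enough.
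\end{proof}

\bigskip
\section{Polarized systems and fields of periodic points}\label{S-appl}
We use the following theorem of Fakhruddin \cite[Corollary 2.2]{Fak03}. Let $\phi$ be an endomorphism of a projective variety $X$ over an infinite field, with $\phi^*L\simeq L^{\otimes d}$ for an ample $L$. Then there are an embedding $\iota:X\to\P^N$, given by a power of $L$, and an endomorphism $\psi$ of $\P^N$ of degree $d$ such that $\psi\circ\iota=\iota\circ\phi$.

Over a number field, $\hat h_\psi\circ\iota$ is a fixed multiple of the canonical height of $(X,\phi,L)$. So, by Theorem \ref{fixed} (i), a field of degree $D$ carries at most $C(D\log2D)^{\dim X}$ points of $X$ of canonical height at most $c/D$. Masser's theorem is the case of multiplication by $2$ on an abelian variety.

\begin{proof}[Proof of Corollary \ref{family}]
(i) By Noetherian induction, it suffices to treat a dense open subset of an integral base $B$. Apply Fakhruddin's theorem to the generic fibre. The maps $\iota$ and $\psi$ spread out over a dense open set $B'$, on which we may assume that the degree of $\iota_b(\mathcal X_b)$ is constant. The coefficients of $\psi_b$ define a morphism from $B'$ to a projective space. Hence $h(\psi_b)=O(\max\{1,h_B(b)\})$ for $b\in B'(K)$. Now apply Theorem \ref{main} to $\psi_b$ and the subvariety $\iota_b(\mathcal X_b)$.

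(ii) Adjoining the $3$-torsion of $A$ multiplies $D$ by at most $3^{4g^2}$. So we may assume that $A$ is the fibre at a point $b\in B(K)$ of the universal family over the moduli space $B$ of principally polarized abelian varieties with level $3$ structure. Multiplication by $2$ on this family is polarized by a symmetric, rigidified, relatively ample line bundle. Its preperiodic points are the torsion points. By Faltings' comparison of heights (see \cite[Chapter V, \S4]{FC} and \cite{Paz}), we have $h_B(b)=O_g(h)$. The assertion follows from (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{fields}]
It suffices to consider large $n$. Then $|S_n|\geq d^{Nn}/2$. For preimages this is clear. For periodic points it follows from the theorem of Briend and Duval \cite{BD}, by which $\phi^{\circ n}$ has $(1+o(1))d^{Nn}$ distinct repelling fixed points.

Let $D=[K_0(S_n):\Q]$. If $\hh\leq1/D$ on $S_n$, then Theorem \ref{fixed} (i) gives $d^n=O(D\log2D)$, and so $D\geq c\,d^n/n$. Otherwise $S_n$ is a set of preimages and $\hh(a)/d^n>1/D$. In this case $D>d^n/\hh(a)$.
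\end{proof}

\begin{rem}
For the map $[x_0^d:\cdots:x_N^d]$, the fixed points of the $n$th iterate generate the field of $(d^n-1)$th roots of unity, whose degree is less than $d^n$. So the bound for periodic points in Corollary \ref{fields} is optimal up to the factor $n$.
\end{rem}

\end{document}
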